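# Classification of Quasifinite Modules over Perfect Formal Distribution Lie Superalgebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathfrak g$ be a $\mathbb Z^r$-graded Lie superalgebra spanned by local fields whose conformal algebra is finitely generated and perfect. We prove that an irreducible quasifinite $\mathfrak g$-module is of highest weight type, or is a loop module, or comes from a finite irreducible conformal module. The algebra need not contain a Virasoro subalgebra, and its homogeneous components may be infinite dimensional. When the conformal algebra is finite, we also determine which modules of highest weight type are quasifinite.

*Mathematics Subject Classification:* 17B10, 17B65, 17B68, 17B69.

## 1. INTRODUCTION

A Lie conformal algebra in the sense of Kac [12] records the commutation relations of a family of local fields. The Fourier modes of these fields span a graded Lie algebra $\mathfrak g$, and two classification problems arise. One concerns finite modules over the conformal algebra [9]. The other concerns graded $\mathfrak g$-modules with finite dimensional components, called quasifinite or Harish-Chandra modules. Taking modes turns a finite conformal module into a quasifinite module with components of bounded dimension. The basic question is whether anything else occurs, apart from highest weight modules and loop modules.

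This question has been studied one family of algebras at a time. Mathieu [17] settled it for the Virasoro algebra. Su [19, 20] treated $\mathcal W_{1+\infty}$ and the central extension $\widehat{\mathcal D^N}$ of the Lie algebra of matrix differential operators on the circle. Su and Xin [21] treated $\mathcal W_\infty$, and Chen, Chen, Liu and Su [8] recently treated the algebras $\mathcal W_{\infty,p}$. Superconformal algebras are dealt with by Martínez, Mathieu and Zelmanov [16], and map superalgebras related to the Virasoro algebra by Cai, Lü and Wang [6]. In several variables there are the theorems of Lu and Zhao [15] on higher rank Virasoro algebras and of Billig and Futorny [3] on vector fields on a torus. Chari [7] obtained an analogous result for integrable modules over affine algebras. These proofs depend on special structure, such as a Witt subalgebra, a root decomposition or, in [8], a reduction to $\mathfrak{sl}_\infty$.

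In this paper we answer the question for all finitely generated perfect conformal superalgebras, twisted or not, in any number of variables (Theorem 2.3). No subalgebra, root decomposition or growth condition is assumed. In one variable it follows that the natural modules of matrix differential operators are universal (Corollary 4.1). We also prove a conjecture of Lin and Su [14] on the Virasoro-like algebra (Corollary 4.2).

The main step is to study the $k$-point functions of a module as modules over a Laurent polynomial ring. Away from the diagonals, the dimension of their supports is bounded independently of $k$. Localizing at a component of maximal dimension then produces a conformal module.

Some other ingredients have precedents. Lemma 3.1 is a form of the kernel argument used in [17, 18, 20]. The module $\hat RV$ of Lemma 3.7 plays the role of the cover in [3]. The growth count in Lemma 3.2 is close in spirit to [11]. The sufficiency in Theorem 2.3(iii) is the argument of [2, 4].

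## 2. NOTATION AND MAIN THEOREM

Fix $r\ge1$ and put $\mathbb T=(\mathbb C^\times)^r$. For $m\in\mathbb Z^r$ let $|m|=\max_\nu|m_\nu|$. A *box* is a ball for this norm. An *exp-polynomial* is a function on $\mathbb Z^r$ of the form $m\mapsto\sum m^j\gamma^mu_{j,\gamma}$, where the sum is finite, $j\in\mathbb Z_+^r$, $\gamma\in\mathbb T$, and the $u_{j,\gamma}$ lie in a vector space. The $\gamma$ that occur are its *exponents*.

Fix a finitely generated subgroup $\Gamma\subset\mathbb T$. The scalar exp-polynomials with exponents in $\Gamma$ form a Noetherian ring $\mathcal E$. Let $\mathfrak m_n\subset\mathcal E$ be the ideal of functions vanishing at $n\in\mathbb Z^r$. All modules and submodules are $\mathbb Z_2$-graded, and $\pm$ denotes a sign coming from parity.

**Definition 2.1.** A *formal distribution superalgebra* is a $\mathbb Z^r$-graded Lie superalgebra $\mathfrak g$ together with an $\mathcal E$-submodule $R\subset\prod_n\mathfrak g_n$ of *fields* $a=(a_n)$, subject to two conditions. The *modes* $a_n$ span $\mathfrak g$, and for $a,b\in R$ there are finitely many nonzero *products* $a_{j,\gamma}b\in R$, with $\gamma\in\Gamma$, such that
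$$[a_m,b_{n-m}]=\sum_{j,\gamma}m^j\gamma^m\,(a_{j,\gamma}b)_n\qquad(m,n\in\mathbb Z^r).\tag{2.1}$$
We call $R$ *perfect* if it is spanned by products, *finitely generated* if finitely many fields generate it under products and multiplication by $\mathcal E$, and *finite* if it is a finitely generated $\mathcal E$-module.

The span of the products is always an $\mathcal E$-submodule. Indeed, if $e(m+m')=\sum e'_i(m)e''_i(m')$, then $e\cdot(a_{j,\gamma}b)=\sum(e'_ia)_{j,\gamma}(e''_ib)$.

For $r=1$ and $\Gamma=1$, the module $R$ is a Lie conformal superalgebra, with $(\partial a)_n=-na_n$ and $[a_\lambda b]=\sum\lambda^ja_{j,1}b$. For larger $r$ it is a pseudo-superalgebra over a polynomial ring [1]. Allowing $\Gamma\neq1$, as in [10], includes twisted algebras, the principal gradation used in [20], and algebras of $q$-difference operators.

A graded module $V=\bigoplus_{n\in\mathbb Z^r}V_n$ is *quasifinite* if every $\dim V_n$ is finite, and *uniformly bounded* if these dimensions are bounded. It is *irreducible* if it is nonzero and has no proper nonzero graded submodule. We write $V^{\mathfrak g}$ for the space of vectors killed by $\mathfrak g$.

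**Definition 2.2.** (a) An irreducible module $V$ is of *highest weight type* if some surjective homomorphism $\ell:\mathbb Z^r\to\mathbb Z$ is bounded above on $\{n\mid V_n\ne0\}$. Its *top* is the sum of the nonzero $V_n$ with $\ell(n)$ maximal. The top is an irreducible module over $\bigoplus_{\ell(m)=0}\mathfrak g_m$, and $V$ is the irreducible quotient of the module induced from it. Following [4], we call the top *exp-polynomial* if it is spanned by finitely many families $s_i(n)\in V_n$ such that, for every $a\in R$,
$$a_ms_i(n)=\sum_{i'}h^a_{ii'}(m,n)\,s_{i'}(m+n)\qquad(\ell(m)=0),\tag{2.2}$$
where the $h^a_{ii'}$ are exp-polynomials with arbitrary exponents.

(b) Let $F$ be a finite dimensional irreducible $\mathfrak g$-module, with no $\mathbb Z^r$-gradation. Let $\mathfrak g$ act on $F\otimes\mathbb C[\mathbb Z^r]$ by $a_m(u\otimes t^n)=a_mu\otimes t^{m+n}$. The irreducible graded quotients of these modules are the *loop modules*.

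(c) A *conformal module* is an $\mathcal E$-module $M$ with an action of $\mathfrak g$ such that, for all $a\in R$, $e\in\mathcal E$ and $s\in M$, we have $a_m(es)=e(\cdot-m)\,a_ms$, and $m\mapsto a_ms$ is an exp-polynomial with exponents in $\Gamma$. It is *finite* if it is finitely generated over $\mathcal E$ and $\bigcap_n\mathfrak m_nM=0$. It is *irreducible* if $\mathfrak gM\ne0$ and it has no proper nonzero conformal submodule. We define graded $\mathfrak g$-modules
$$V(M)=\bigoplus_nM/\mathfrak m_nM,\qquad L(M)=V(M)/V(M)^{\mathfrak g}.$$

For $r=1$, the modules in (a) are the highest and lowest weight modules. If also $\Gamma=1$, the finite irreducible modules in (c) are the usual ones. They are free over $\mathbb C[\partial]$ (see the proof of Corollary 4.1), so the intersection condition is automatic.

Our main result is the following.

**Theorem 2.3.** *Suppose that $R$ is finitely generated and perfect.*

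*(i) An irreducible quasifinite $\mathfrak g$-module is either uniformly bounded, or of highest weight type with uniformly bounded top.*

*(ii) The irreducible uniformly bounded modules are exactly the loop modules and the modules $L(M)$, where $M$ is a finite irreducible conformal module. Moreover, $L(M)$ determines $M$ up to isomorphism.*

*(iii) If $R$ is finite, then an irreducible module of highest weight type is quasifinite if and only if its top is exp-polynomial.*

The hypotheses are easy to check. They hold with $R$ finite for the Virasoro, higher rank Virasoro, affine and superconformal algebras, and for vector fields on a torus. They are preserved by tensoring with a finitely generated unital commutative algebra.

For $\widehat{\mathcal D^N}$, take the fields $m\mapsto t^mD^jA$, where $D=t\frac d{dt}$ and $A\in gl_N$, together with the central element placed in degree $0$. The coefficient of $m$ in $[t^mD^k,t^{n-m}D^jA]$ is $-(j+k)t^nD^{j+k-1}A$ plus terms of lower order. The case $k=1$ gives perfectness, since the central field is a product by the formula for $[t^m,t^{-m}]$. The case $k=2$ gives finite generation. The same computation gives finite generation for $\mathcal W_{\infty,p}$, and perfectness is shown in the proof of [8, Proposition 2.2].

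Su [20] derived the classification of finite $gc_N$-modules from that of uniformly bounded $\widehat{\mathcal D^N}$-modules. Part (ii) shows that, for irreducible modules and apart from loop modules, these two problems are always equivalent.

The theorem does not list the finite conformal modules of a given $R$, and it does not treat reducible indecomposable modules. For infinite $R$ it does not decide which highest weight modules are quasifinite; for differential operators this is done in [5, 13].

## 3. PROOF OF THEOREM 2.3

Throughout this section $R$ is finitely generated and perfect. Thus $R$ has countable dimension and $\mathfrak g=[\mathfrak g,\mathfrak g]$. We write $V^*$ for the graded dual of $V$.

Put $a(z)=\sum_ma_mz^{-m}$. For a Laurent polynomial $\varphi=\sum\varphi_my^m$ put $a[\varphi]=\sum\varphi_ma_m$. With $D_\nu=y_\nu\,\partial/\partial y_\nu$, formula (2.1) becomes
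$$[a[\varphi],b(z)]=\sum_{j,\gamma}(D^j\varphi)(\gamma z)\,(a_{j,\gamma}b)(z).\tag{3.1}$$

A *recurrence* over a commutative ring is a polynomial in one variable whose leading and constant coefficients are units. Suppose that a formal series in $y=(y_1,\dots,y_r)$ is killed by a recurrence in each $y_\nu$. Then all its coefficients are linear combinations of those in any sufficiently large box. Over $\mathbb C$, such series are exactly those whose coefficients form an exp-polynomial.

In particular, finitely many functions $m^j\gamma^m$ are linearly independent on every sufficiently large box. So for $a,b\in R$ there is $K$ such that, for all $m,m'$,
$$(a_{j,\gamma}b)_{m+m'}\in\operatorname{span}\{[a_{m+d},b_{m'-d}]\mid |d|\le K\}.\tag{3.2}$$

Choose finitely many generators of $R$, each of definite parity. Write each as an $\mathcal E$-combination of iterated products of at least two generators. Let $X$ be the finite set consisting of the generators and all subproducts that occur. Every element of $X$ is then an $\mathcal E$-combination of products of two elements of $X$. Put $X_m=\{a_m\mid a\in X\}$. By (3.2) we can fix $K\ge1$ such that
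$$X_{m+m'}\subset\operatorname{span}\{[a_{m+d},b_{m'-d}]\mid a,b\in X,\ |d|\le K\}\quad\text{for all }m,m'.\tag{3.3}$$

Let $V$ be a graded module. Call $v\in V$ *$n$-restricted* if, for all $a\in R$ and $d\in\mathbb Z^r$, we have $a_{pn+d}v=0$ for all large integers $p$. Thus $0$-restricted means $v\in V^{\mathfrak g}$. For $n,q\in\mathbb Z^r$ define
$$\iota_{n,q}:V_n\to Z_q=\bigoplus_{a\in X,\ |d|\le3K}V_{q+d},\qquad v\mapsto(a_{q-n+d}\,v)_{a,d}.$$

The proof consists of nine lemmas.

**Lemma 3.1.** *(a) The $n$-restricted vectors form a graded submodule. A vector that is $n$-restricted and $n'$-restricted is $(n+n')$-restricted.*

*(b) Every vector in $\ker\iota_{n,q}$ is $(q-n)$-restricted.*

*Proof.* The first assertion of (a) follows from (2.1). The second follows from (3.2), since $R$ is spanned by products.

For (b), suppose that $X_mv=0$ on two boxes of radii $w,w'\ge K$. By (3.3), $X_mv=0$ on the box of radius $w+w'-2K$ centred at the sum of the two centres. Starting from $v\in\ker\iota_{n,q}$, induction gives $X_mv=0$ for $|m-p(q-n)|\le(p+2)K$ and all $p\geq1$. So the required vanishing holds for $a\in X$. By (3.2), the fields for which it holds form an $\mathcal E$-submodule closed under products. Hence it holds for all of $R$. ∎

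Call a real linear form on $\mathbb Z^r$ *irrational* if it is not a multiple of a rational form. A quasifinite module is *tempered* if there is a form $\ell$, either zero or irrational, such that $\dim V_n$ is bounded on every strip $|\ell(n)|\le C$. Uniformly bounded modules are tempered, with $\ell=0$.

Let $\mathcal O_k$ be the ring of Laurent polynomials in $z_1,\dots,z_k\in\mathbb T$, and let $\mathcal F_k$ be the $\mathcal O_k$-module of all formal series in these variables. A *$k$-point function* of $V$ is a series
$$G=\langle v^*,c^1(z_1)\cdots c^k(z_k)v\rangle\in\mathcal F_k\qquad(v\in V,\ v^*\in V^*,\ c^i\in R).\tag{3.4}$$
A prime $\mathfrak p\subset\mathcal O_k$ is *separated* if its variety lies in no diagonal $z_i=\gamma z_{i'}$ with $i\ne i'$ and $\gamma\in\Gamma$. It is a *support prime* if it is separated and contains $\operatorname{Ann}G$ for some $k$-point function $G$. For such $\mathfrak p$ we put
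$$\Lambda=(\mathcal O_k)_{\mathfrak p},\qquad\mathcal N=(\mathcal F_k)_{\mathfrak p},\qquad\kappa=\Lambda/\mathfrak p\Lambda.$$
The image of $G$ in $\mathcal N$ is nonzero.

**Lemma 3.2.** *If $V$ is tempered, then every support prime satisfies $\dim\mathcal O_k/\mathfrak p\le2r^2$, for every $k$.*

*Proof.* A prime containing the annihilator of a sum contains the annihilator of a summand. Since $R$ is perfect, we may therefore assume in (3.4) that $v,v^*$ are homogeneous and that $c^i=b^i{}_{j_i,\gamma_i}a^i$, with $a^i,b^i$ of definite parity. Choose $N$ and a finite set $\Gamma_0\subset\Gamma$ such that all nonzero products $b^i{}_{j,\gamma}a^{i'}$ and $b^i{}_{j,\gamma}c^{i'}$ have $|j|<N$ and $\gamma\in\Gamma_0$.

We first interpolate. Since $\mathfrak p$ is separated, the ideals of the points $y=\gamma z_{i'}$ ($\gamma\in\Gamma_0$, $1\le i'\le k$) are pairwise comaximal in $\Lambda[y^{\pm1}]$. By the Chinese remainder theorem, the values
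$$(D^{j'}\varphi)(\gamma z_{i'})\qquad(|j'|<N,\ \gamma\in\Gamma_0,\ 1\le i'\le k)\tag{3.5}$$
of a polynomial $\varphi\in\Lambda[y^{\pm1}]$ can be prescribed arbitrarily. Fix $\psi_{i,j}$ for which $(D^j\psi_{i,j})(\gamma_iz_i)=1$ and all the other values (3.5) vanish.

We have $D^j(y^m\psi)=y^m(D+m)^j\psi$. So for each $m$ there is a $\mathbb C$-linear combination $\psi$ of the $\psi_{i,j}$ such that $\varphi=y^m\psi$ satisfies $(D^{j_i}\varphi)(\gamma_iz_i)=z_i^m$, while its other values (3.5) vanish.

Consider a product $u^1(z_1)\cdots u^k(z_k)$ with $u^{i'}\in\{a^{i'},c^{i'}\}$ for all $i'$ and $u^i=a^i$. By (3.1), its supercommutator with $b^i[\varphi]$ is $\pm z_i^m$ times the product in which $a^i$ is replaced by $c^i$. This is an identity of matrix coefficients in $\mathcal N$. Applying it for $i=1,\dots,k$, we obtain
$$z_1^{m_1}\cdots z_k^{m_k}G\ \in\ \Lambda_0\cdot\operatorname{span}\{\langle u^*,a^1(z_1)\cdots a^k(z_k)u\rangle\}.\tag{3.6}$$
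Here $\Lambda_0\subset\Lambda$ is a finite dimensional subspace independent of $m_1,\dots,m_k$. The vectors $u,u^*$ are obtained from $v,v^*$ by applying at most $k$ modes of the $b^i$, whose degrees lie within a fixed distance of the $m_i$.

We now count. Let $C$ be the sum of the absolute values of the coefficients of $\ell$, and put
$$P_w=\{m\in\mathbb Z^r\mid|m|\le w,\ |\ell(m)|\le C\}.$$
If all $m_i\in P_w$, then $u$ and $u^*$ lie in spaces of dimension $O(w^r)$, because $V$ is tempered. Hence the left sides of (3.6) span a space of dimension $O(w^{2r})$. The annihilator of $G$ in $\Lambda$ lies in $\mathfrak p\Lambda$. So the monomials $z_1^{m_1}\cdots z_k^{m_k}$ with all $m_i\in P_w$ span a $\mathbb C$-subspace of $\kappa$ of dimension $O(w^{2r})$.

Let $\kappa_i\subset\kappa$ be the subfield generated over $\mathbb C$ by the coordinates of $z_1,\dots,z_i$. Suppose that $\kappa_i/\kappa_{i-1}$ is transcendental. Then $\kappa_i$ has a discrete valuation that is trivial on $\kappa_{i-1}$ and nonzero on some coordinate of $z_i$. The value of $z_i^m$ is a nonzero integral linear form in $m$. Since $\ell$ is zero or irrational, this form does not vanish on the real kernel of $\ell$.

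Every point of that kernel is within distance $1$ of a lattice point with $|\ell|\le C$. So the form takes at least $\varepsilon w$ values on $P_w$, for some $\varepsilon>0$ and all large $w$. The corresponding monomials $z_i^m$ are linearly independent over $\kappa_{i-1}$.

If $\tau$ of the extensions $\kappa_i/\kappa_{i-1}$ are transcendental, multiplying these monomials gives at least $(\varepsilon w)^\tau$ linearly independent elements. Hence $\tau\le2r$, and $\kappa$ has transcendence degree at most $r\tau\le2r^2$. ∎

A nonzero module has a support prime, as one sees by taking $k=0$. By Lemma 3.2, a nonzero tempered module has a support prime whose dimension is maximal over all $k$.

**Lemma 3.3.** *Let $V$ be tempered, and let $\mathfrak p\subset\mathcal O_k$ be a support prime of maximal dimension. Regard series in $z_1,\dots,z_k$ and further variables as series in the further variables with coefficients in $\mathcal N$.*

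*(a) Every $(k+1)$-point function, with the further variable $y$ in any position, is killed by a recurrence over $\Lambda$ in each $y_\nu$.*

*(b) Every function $\langle v^*,a(y')b(y)c^1(z_1)\cdots c^k(z_k)v\rangle$ is killed by a recurrence over $\Lambda$ in each $y_\nu$.*

*Proof.* Let $H$ be the function in question. Let $I$ be the ideal generated by $\operatorname{Ann}H$ in $\Lambda[y^{\pm1}]$, or in $\Lambda[y^{\pm1},y'^{\pm1}]$ in case (b). There are finitely many minimal primes $\mathfrak q$ over $I$. We identify them with primes of $\mathcal O_{k+1}$ or $\mathcal O_{k+2}$.

Each satisfies $\mathfrak q\cap\mathcal O_k\subset\mathfrak p$, so it lies on no diagonal $z_i=\gamma z_{i'}$. There are three possibilities.

1. The prime $\mathfrak q$ is separated. Then it is a support prime, and its dimension is at most that of $\mathfrak p$. This forces $\mathfrak q\cap\mathcal O_k=\mathfrak p$, and forces each $y_\nu$ to be algebraic over $\kappa$ modulo $\mathfrak q$. Lifting the minimal polynomial gives a recurrence over $\Lambda$ in $y_\nu$ that lies in $\mathfrak q$.
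2. It lies on a diagonal $y=\gamma z_i$. Again it contains a recurrence over $\Lambda$ in each $y_\nu$.
3. It lies on a diagonal $y'=\gamma z_i$ or $y'=\gamma y$. Then it contains a recurrence over $\Lambda[y^{\pm1}]$ in each coordinate of $y'$.

If we choose one element from each $\mathfrak q$, then a power of their product lies in $I$. In case (a) the third possibility does not occur, and the assertion follows.

In case (b), fix $\nu$. We obtain a recurrence $f(y_\nu)$ over $\Lambda$ such that $fH$ is killed by a recurrence over $\Lambda[y^{\pm1}]$ in each coordinate of $y'$. So the coefficients of $fH$ with respect to $y'$ are $\Lambda[y^{\pm1}]$-combinations of finitely many of them. Each of these is $f$ times a $(k+1)$-point function, in which a mode of $a$ has been absorbed into $v^*$. By (a), a single recurrence in $y_\nu$ kills these finitely many coefficients. Its product with $f$ kills $H$. ∎

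**Lemma 3.4.** *In a tempered module $V$, every $n$-restricted vector lies in $V^{\mathfrak g}$.*

*Proof.* Let $V'$ be the submodule of $n$-restricted vectors, and put $V''=\mathfrak gV'$. Since $\mathfrak g$ is perfect, $\mathfrak gV''=V''$.

Suppose that $V''\ne0$. Choose a support prime of maximal dimension for $V''$, and a function (3.4) that is nonzero in $\mathcal N$. The vector $v$ is a sum of vectors $b_mu$ with $u\in V''$. By Lemma 3.3(a), the series
$$\langle v^*,c^1(z_1)\cdots c^k(z_k)b(y)u\rangle\in\mathcal N[[y^{\pm1}]]$$
is killed by a recurrence in each $y_\nu$. Its coefficients vanish on arbitrarily large boxes, because $u$ is $n$-restricted. So the series is zero. Hence $G=0$ in $\mathcal N$, a contradiction. ∎

**Lemma 3.5.** *An irreducible quasifinite module $V$ that is not uniformly bounded is of highest weight type, with uniformly bounded top.*

*Proof.* Let $\Sigma$ be the set of $n$ for which $V$ has a nonzero $n$-restricted vector. By Lemma 3.1(a), all vectors of $V$ are then $n$-restricted, and $\Sigma$ is closed under addition. Also $0\notin\Sigma$, since $V$ is nontrivial. By Lemma 3.1(b), $\iota_{n,q}$ is injective whenever $q-n\notin\Sigma$.

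Choose $n_0$ with $\dim V_{n_0}>\dim Z_0$. Then $-n_0\in\Sigma$. The same argument for the irreducible module $V^*$ shows that all its vectors are $n_0$-restricted.

The convex hull of $\Sigma$ does not contain $0$. Otherwise $0$ would be a rational convex combination of elements of $\Sigma$, and clearing denominators would give $0\in\Sigma$. So there is a nonzero real form $\ell$ with $\ell\ge0$ on $\Sigma$. It follows that
$$\iota_{n,q}\text{ is injective whenever }\ell(q)<\ell(n).\tag{3.7}$$
In particular, $\dim V_n$ is bounded on every half-space $\ell(n)\ge-C$.

If $\ell$ were irrational, then $V$ would be tempered, and Lemma 3.4 would contradict $-n_0\in\Sigma$. After positive rescaling we may thus assume that $\ell$ maps $\mathbb Z^r$ onto $\mathbb Z$.

It remains to bound $\ell$ on the support. Fix $d\in\mathbb Z^r$. For $p>0$ we have $pn_0\notin\Sigma$, so $\iota_{d-pn_0,\,d}$ is injective. For large $p$ this map is zero, because $Z_d$ is finite dimensional and $V^*$ is $n_0$-restricted. Hence $V_{d-pn_0}=0$ for large $p$. Applying this to all $|d|\le3K$ gives $Z_q=0$ for some $q$. By (3.7), $V_n=0$ whenever $\ell(n)>\ell(q)$. ∎

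A *section* of a graded module $V$ is an element $s=(s(n))$ of $\overline V=\prod_nV_n$. The algebra $\mathfrak g$ acts on $\overline V$ by $(a_ms)(n)=a_ms(n-m)$, and scalar exp-polynomials act by pointwise multiplication. Call $s$ *local* if $m\mapsto a_ms$ is an exp-polynomial, with arbitrary exponents, for every $a\in R$.

**Lemma 3.6.** *A nontrivial irreducible uniformly bounded module $V$ has a nonzero local section.*

*Proof.* By Lemmas 3.1(b) and 3.4, all the maps $\iota_{n,0}$ are injective. Choose a support prime of maximal dimension and a function (3.4) that is nonzero in $\mathcal N$. Then
$$s=c^1(z_1)\cdots c^k(z_k)v\in\prod_n(V_n\otimes\mathcal N)$$
is a nonzero section with coefficients in $\mathcal N$.

Let $b\in R$. Apply Lemma 3.3(b) to the finitely many series $\langle u^*,a(y')b(y)s\rangle$, where $a\in X$ and $u^*$ runs through a basis of $\bigoplus_{|d|\le3K}(V_d)^*$. We obtain recurrences $f_{b,\nu}(y_\nu)$ over $\Lambda$ that kill all of them. Injectivity of the maps $\iota_{n,0}$ gives
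$$f_{b,\nu}(y_\nu)\,b(y)s=0\qquad(1\le\nu\le r).\tag{3.8}$$

We now specialize to $\mathbb C$. Let $b$ run through a countable spanning set of $R$ containing $X$. Let $A\subset\Lambda$ be the $\mathbb C$-subalgebra generated by the coefficients of the $f_{b,\nu}$ and the inverses of their leading and constant coefficients. It has countable dimension.

Let $\mathcal N_0\ne0$ be the $A$-submodule of $\mathcal N$ generated by the coordinates of all the $s(n)$. By injectivity of the $\iota_{n,0}$, it is also generated by the elements $\langle u^*,a_ms\rangle$, with $u^*$ and $a$ as above. By (3.8), finitely many $m$ suffice. So $\mathcal N_0$ is finitely generated, and it has a simple quotient.

This quotient is a residue field of $A$. It has countable dimension over $\mathbb C$, so it equals $\mathbb C$. The image of $s$ is a nonzero section of $V$, and it is local by (3.8). ∎

For $a\in R$ and $v\in V$ put $\hat av=\sum_ma_mv\in\overline V$. The span $\hat RV$ of these sections is stable under $\mathcal E$, and by (2.1) it is stable under $\mathfrak g$.

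**Lemma 3.7.** *(a) If $M$ is a finite irreducible conformal module, then $V(M)^{\mathfrak g}$ is the unique maximal graded submodule of $V(M)$. The module $L(M)$ is nontrivial, irreducible and uniformly bounded, and $M\cong\hat RL(M)$.*

*(b) Let $V$ be a nontrivial irreducible module. If $\overline V$ contains a nonzero conformal module that is finitely generated over $\mathcal E$, then $M=\hat RV$ is a finite irreducible conformal module and $V\cong L(M)$.*

*Proof.* If a section satisfies $a_ms=\sum e_i(m)s_i$, then comparing components gives
$$\hat a\,s(n)=\sum e_i(\cdot-n)\,s_i.$$
Consequently, a conformal module $M'\subset\overline V$ whose components span $V$ contains $\hat RV$. If $V$ is irreducible, this applies to every nonzero conformal module $M'\subset\overline V$.

For (a), regard $M$ as a space of sections of $V(M)$. Let $V'$ be a graded submodule not contained in $V(M)^{\mathfrak g}$. Then $\hat av\ne0$ for some $v\in V'$ and $a\in R$. This section belongs to $M$ and has all its components in $V'$. The elements of $M$ with all components in $V'$ form a conformal submodule, so they exhaust $M$. Hence $V'=V(M)$.

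The action on $V(M)$ is nonzero, so $L(M)$ is irreducible. It is nontrivial because $\mathfrak g$ is perfect, and uniformly bounded because $M$ is finitely generated. The natural map $M\to\overline{L(M)}$ is nonzero, hence injective. Its image contains the nonzero submodule $\hat RL(M)$, and so equals it.

For (b), the nonzero module $\hat RV$ lies in every nonzero conformal submodule of $\overline V$. It is therefore irreducible, and it is finite because $\mathcal E$ is Noetherian. Evaluation of sections maps $V(\hat RV)$ onto $V$, and (a) applies. ∎

**Lemma 3.8.** *An irreducible uniformly bounded module $V$ is a loop module, or is isomorphic to $L(M)$ for a finite irreducible conformal module $M$.*

*Proof.* A trivial irreducible module is a loop module, so assume that $V$ is nontrivial. Let $\mathcal L\ne0$ be its space of local sections. The identity
$$a_mb_ns=\pm b_na_ms+\sum_{j,\gamma}m^j\gamma^m(a_{j,\gamma}b)_{m+n}s\tag{3.9}$$
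shows that $\mathcal L$ is stable under $\mathfrak g$.

For a coset $\omega\in\mathbb T/\Gamma$ and $s\in\mathcal L$, let $a^\omega_ms$ be the part of the exp-polynomial $m\mapsto a_ms$ with exponents in $\omega$. Both sides of (3.9) are exp-polynomials in $(m,n)$. Comparing exponents shows that the operators $a_m^\omega$ satisfy (2.1), and that operators belonging to different cosets supercommute. For $e\in\mathcal E$ we also have $(ea)^\omega_m=e(m)a^\omega_m$ and $a_m^\omega(es)=e(\cdot-m)a_m^\omega s$.

Formula (2.1) makes $\bigoplus_nR/\mathfrak m_nR$ a formal distribution superalgebra with the same fields $R$, and this algebra maps onto $\mathfrak g$. The operators $a^\omega_m$ define a representation $\rho^\omega$ of it. The given action is $\sum_\omega\rho^\omega$.

For a set $\Omega$ of cosets, let $\mathcal L(\Omega)$ consist of the local sections killed by $\rho^\omega$ for all $\omega\notin\Omega$. This space is stable under $\mathcal E$ and under every $\rho^\omega$. Since the finite set $X$ generates $R$, every local section lies in $\mathcal L(\Omega)$ for some finite $\Omega$. Choose a minimal finite $\Omega$ with $M=\mathcal L(\Omega)\ne0$. It is nonempty, because $V^{\mathfrak g}=0$.

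The map that sends $s\in M$ to the function $n\mapsto\iota_{n,0}s(n)$ is injective and $\mathcal E$-linear. Its values are $Z_0$-valued exp-polynomials with exponents in the inverses of the cosets in $\Omega$. These form a finitely generated $\mathcal E$-module. Hence $M$ is finitely generated.

Suppose first that $\Omega=\{c\Gamma\}$. Multiplication by the function $c^n$ carries $M$ to $\mathcal L(\{\Gamma\})$, which is a conformal module. Lemma 3.7(b) then applies.

Now suppose that $|\Omega|\ge2$. Fix $\omega\in\Omega$ and recurrences $f_1,\dots,f_r$ over $\mathbb C$. We claim that
$$P=\{s\in M\mid f_\nu(y_\nu)\,a^\omega(y)s=0\text{ for all }a\in X\text{ and all }\nu\}$$
is finite dimensional. Under $\rho^\omega$, the space $\widetilde V=\bigoplus_nM/\mathfrak m_nM$ is a uniformly bounded module, and $M$ embeds in its space of sections. Form the maps $\iota_{n,0}$ for $\widetilde V$. For $s\in P$, the function $n\mapsto\iota_{n,0}(s+\mathfrak m_nM)$ lies in a fixed finite dimensional space of exp-polynomials. If this function vanishes, then Lemmas 3.1(b) and 3.4 show that $\rho^\omega$ kills $s$. Then $s=0$ by the minimality of $\Omega$. This proves the claim.

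The space $P$ is stable under $\rho^{\omega'}$ for every $\omega'\ne\omega$, and every element of $M$ lies in some such space. Since $|\Omega|\ge2$, it follows that every $\rho^{\omega'}$ acts locally finitely on $M$. These finitely many representations supercommute, so $\mathfrak g$ acts locally finitely on $M$.

Let $F\subset M$ be a finite dimensional irreducible $\mathfrak g$-submodule. Then $s\otimes t^n\mapsto s(n)$ maps $F\otimes\mathbb C[\mathbb Z^r]$ onto $V$. So $V$ is a loop module. ∎

**Lemma 3.9.** *Suppose that $R$ is finite and that $V$ is irreducible of highest weight type. Then $V$ is quasifinite if and only if its top is exp-polynomial.*

*Proof.* Choose coordinates so that $\ell(n)=n_r$. Let $Y$ be a finite set generating the $\mathcal E$-module $R$.

Suppose that the top is exp-polynomial, and fix $n$. The space $V_n$ is spanned by vectors $a^1_{m_1}\cdots a^k_{m_k}s_i(n')$, where $a^1,\dots,a^k\in Y$ and $\ell$ is negative on $m_1,\dots,m_k$. By irreducibility, a vector of $V_n$ is determined by its images in the top under products $b^1_{q_1}\cdots b^{k'}_{q_{k'}}$, where $b^1,\dots,b^{k'}\in Y$ and $\ell$ is positive on $q_1,\dots,q_{k'}$. Only finitely many choices of $i,k,k'$, of the fields, and of the values of $\ell$ occur.

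For each choice, reorder the modes by (2.1) and then use (2.2). The image takes the form
$$\sum_{i'}H_{i'}(q,m)\,s_{i'}(n+q_1+\dots+q_{k'}),$$
where the $H_{i'}$ are exp-polynomials in all the indices. As functions of $q$, they lie in a finite dimensional space independent of $m$. Thus $V_n$ embeds in a finite dimensional space.

Conversely, suppose that $V$ is quasifinite. The assertion is clear if $r=1$ or if $V$ is trivial, so exclude these cases. All vectors are $n$-restricted when $\ell(n)>0$. By Lemma 3.1(a), no nonzero vector is $n$-restricted when $\ell(n)<0$. So (3.7) holds, and each *layer* $\bigoplus_{\ell(n)=p}V_n$ is uniformly bounded.

Regard $\mathfrak g$ as a formal distribution superalgebra in the first $r-1$ variables. Its fields are the finite sums of restrictions of fields of $R$ to the hyperplanes $\ell=p$. They form a space of countable dimension. This space is perfect by (3.2), and perfectness is the only property of $R$ used in Lemmas 3.2 and 3.3.

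The proofs of Lemmas 3.2, 3.3 and 3.6 apply in this setting, with the fields and the vectors $v,v^*$ chosen homogeneous for $\ell$. Indeed, the vectors $u,u^*$ in (3.6) lie in finitely many layers, so the count in Lemma 3.2 is unchanged. In Lemma 3.6, injectivity is needed only on the layer containing $s$ and on the layer containing $b(y)s$. On each layer it is supplied by (3.7), using finitely many restricted fields and a finite dimensional target.

Hence some layer has a nonzero section $s$ for which $m\mapsto a_ms$ is an exp-polynomial on every hyperplane $\ell(m)=p$, for every $a\in R$. By (3.9), the components of such sections span a submodule. So we may assume that $s$ is a section of the top.

Fix $q$ such that $\ell(q)$ is smaller than the value of $\ell$ on the top. Let $J$ be the finite set consisting of $0$ and the values of $\ell$ on the degrees of the modes used by $\iota_{n,q}$ on the top. Let $\Gamma'$ be generated by the projection of $\Gamma$ and the exponents of $m\mapsto a_ms$ on the hyperplanes $\ell\in J$, for $a\in Y$. This is a finitely generated group. Let $\mathcal E'$ be the corresponding ring of exp-polynomials in $r-1$ variables.

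Let $M'$ be the space of sections $s'$ of the top for which $m\mapsto a_ms'$ is an exp-polynomial with exponents in $\Gamma'$ on each of these hyperplanes, for all $a\in R$. It contains $s$. It is stable under $\mathcal E'$, and by (3.9) it is stable under the modes with $\ell=0$. The maps $\iota_{n,q}$ embed it in $\mathcal E'\otimes Z_q$. So $M'$ has finitely many generators over $\mathcal E'$. Their components span the top and satisfy (2.2). ∎

Part (i) of Theorem 2.3 is Lemma 3.5. Part (ii) follows from Lemmas 3.7 and 3.8, since loop modules are clearly uniformly bounded. Part (iii) is Lemma 3.9.

## 4. APPLICATIONS

We first show that the natural modules of matrix differential operators studied in [20] are universal in one variable. In the super case, matrices carry a $\mathbb Z_2$-gradation.

**Corollary 4.1.** *Let $r=1$ and $\Gamma=1$, and let $R$ be finitely generated and perfect. Let $V$ be an irreducible quasifinite module that is not a highest weight, lowest weight or loop module. Then, for some $N$, there is a graded homomorphism from $\mathfrak g$ to the algebra of $N\times N$ matrix differential operators on the circle such that $V$ is the quotient of $\mathbb C^N[t,t^{-1}]$ by a finite dimensional trivial submodule. In particular, $\dim V_n=N$ for all but finitely many $n$.*

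*Proof.* By Theorem 2.3, $V=L(M)$ for a finite irreducible conformal module $M$ over $\mathcal E=\mathbb C[x]$. The invariants of $M$ form a proper conformal submodule, so they are zero. If $es=0$ with $e\neq0$, then $e(x-m)a_ms=0$ for all $m$. The leading coefficient in $m$ shows that $a_ms=0$, so $s=0$. Thus $M$ is free, say of rank $N$.

It follows that $V(M)=\mathbb C^N[t,t^{-1}]$, and that $a_m$ acts as $t^mA_a(m,D)$ for a polynomial matrix $A_a$. Since $M$ has no invariants, the coefficients of the matrices $A_a(m,x)$ with respect to $m$ have no common kernel over $\mathbb C(x)$. They therefore have no common kernel at $x=n$ for all but finitely many $n$. So $V(M)^{\mathfrak g}$ is finite dimensional. ∎

The *Virasoro-like algebra* has a basis consisting of elements $e_{m,k}$, with $(m,k)\in\mathbb Z^2\setminus\{0\}$, and central elements $c_1,c_2$. With $e_{0,0}=0$, the bracket is
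$$[e_{m,k},e_{n,l}]=(kn-ml)e_{m+n,k+l}+\delta_{m+n,0}\,\delta_{k+l,0}(mc_1+kc_2).$$
It is perfect, and simple modulo its centre. We grade it by the first index. The following statement was conjectured in [14, Remark 3.8].

**Corollary 4.2.** *The Virasoro-like algebra has no nontrivial irreducible uniformly bounded $\mathbb Z$-graded module.*

*Proof.* Define fields by $e^k_m=e_{m,k}$ for $k\ne0$, by $h_m=me_{m,0}+\delta_{m,0}c_2$, and by $\zeta_m=\delta_{m,0}c_1$. The field $\zeta$ is central, and
$$[e^k_m,e^l_{n-m}]=(kn-(k+l)m)\,e^{k+l}_n\quad(k+l\ne0),\qquad[e^k_m,e^{-k}_{n-m}]=kh_n+m\zeta_n,$$
$$[e^k_m,h_{n-m}]=k(n-m)^2e^k_n,\qquad[h_m,h_{n-m}]=-m^3\zeta_n.$$
So these fields span, over $\mathcal E=\mathbb C[x]$, a perfect $R$ generated by $e^1$ and $e^{-1}$. The algebra has no nontrivial finite dimensional modules. By Theorem 2.3(ii), it remains to exclude a finite irreducible conformal module $M$.

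As in Corollary 4.1, $V(M)=\mathbb C^N[t,t^{-1}]$. The element $e_{x-y,k}$ maps degree $y$ to degree $x$ by a matrix $A_k(x,y)$. This matrix is polynomial for $k\ne0$. For $k=0$ and $x\neq y$ it is a polynomial divided by $x-y$. For $k\neq0$, the relation $[e_{0,k},e_{m,l}]=km\,e_{m,k+l}$ with $m\neq0$ gives
$$A_k(x,x)A_l(x,y)-A_l(x,y)A_k(y,y)=k(x-y)A_{k+l}(x,y).\tag{4.1}$$

Let $E$ be the span of all the $A_l$ over $\mathbb C(x,y)$. By (4.1) with $k=1$, there is a linear operator $\Theta$ on $E$ with $\Theta A_l=A_{l+1}$. Let $\theta$ be an eigenvalue of $\Theta$ in an algebraic closure of $\mathbb C(x,y)$. By (4.1), for $k=1,2$ the element $k(x-y)\theta^k$ is the difference of an eigenvalue of $A_k(x,x)$ and an eigenvalue of $A_k(y,y)$. Hence $\partial_x\partial_y\big((x-y)\theta^k\big)=0$ for $k=1,2$.

These two equations give
$$\theta_y-\theta_x+(x-y)\theta_{xy}=0,\qquad\theta_x\theta_y=0,$$
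so $\theta$ is constant. The characteristic polynomial $\sum p_kT^k$ of $\Theta$ therefore has coefficients in $\mathbb C$, and $\sum p_kA_k=0$. Thus the noncentral element $\sum p_ke_{1,k}$ acts by zero on $V(M)$. Since the algebra is perfect and simple modulo its centre, the whole action is zero. This is a contradiction. ∎

**Remark 4.3.** Finite generation cannot be omitted from Theorem 2.3. For $l\ge0$ put $p_l(x)=\prod_{|i|<l}(x-i)$. Let $\mathfrak g$ be spanned by the operators
$$t^mD^jp_l(D)E_{kl}\qquad(m\in\mathbb Z,\ j,k,l\ge0)$$
on $\bigoplus_{l\ge0}\mathbb C[t,t^{-1}]\varepsilon_l$, where the $E_{kl}$ are matrix units. Varying $m$ gives fields that span a perfect $R$ over $\mathbb C[x]$.

The vectors $t^n\varepsilon_l$ with $|n|<l$ span a trivial submodule. The quotient $V$ is irreducible, since $t^mp_l(D)E_{kl}$ sends $t^n\varepsilon_l$ to a nonzero multiple of $t^{m+n}\varepsilon_k$ when $|n|\ge l$, and kills the other summands. We have $\dim V_n=|n|+1$ for all $n$. So $V$ is quasifinite, but it is neither uniformly bounded nor of highest weight type.
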